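# The topology of random colored 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the bipartite 4-colored graphs on $2p$ vertices that encode closed 3-manifolds. They are sampled uniformly, or with the weight $N^{-\omega}$ of colored tensor models, where $\omega$ is the Gurau degree. We determine the homeomorphism type of the random manifold as $p\to\infty$, uniformly in $N\ge1$. With probability $1-p^{-1/3+o(1)}$, it is a connected sum of copies of $S^1\times S^2$ and of $\mathbb{RP}^3$, and the number of the latter has bounded mean. In the uniform case there are $p/3-p^{2/3+o(1)}$ copies of $S^1\times S^2$, the summand $\mathbb{RP}^3$ occurs with probability bounded away from zero, and the triangulation has about $p^{2/3}$ vertices.

## 1. Introduction

Take $2p$ tetrahedra with corners colored $0,1,2,3$, and glue their triangles in pairs, respecting colors and orientations. The dual of this complex is a bipartite 4-colored graph, and every closed orientable 3-manifold arises in this way [Pez]. These graphs are also the Feynman diagrams of colored tensor models, where a graph of Gurau degree $\omega$ has weight $N^{-\omega}$, a discrete Einstein–Hilbert weight [Gur]. Carrance [Car] studied the uniform graph $U^3_p$ and related models. She found that their complexes are degenerate, and proposed turning to distributions that depend on the degree. Here we weight by the degree, we require the complex to be a manifold, and we determine which manifold it is.

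Let $\mathcal M_p$ be the set of rooted connected bipartite 4-colored graphs on $2p$ vertices whose complex $\Delta(G)$ is a manifold. For $N\ge1$, which may depend on $p$, the **manifold model** is
$$\mathbb P_p(G)=\frac{N^{-\omega(G)}}{Z_p},\qquad Z_p=\sum_{G\in\mathcal M_p}N^{-\omega(G)}.$$
For $N=1$, this is $U^3_p$ conditioned to encode a connected manifold.

**Theorem 1.1.** *There are an absolute constant $C$ and integer random variables $h,r\ge0$ such that, for all large $p$ and all $N\geq1$, with probability at least $1-(\ln p)^Cp^{-1/3}$,*
$$\Delta(G)\;\cong\;\#^{h}(S^1\times S^2)\;\#\;\#^{r}\,\mathbb{RP}^3 .$$
*Moreover $\mathbb E[r]\le C\min(1,p/N^3)$, $3h\le\omega$, and $\mathbb E[\omega-3h]\le(\ln p)^Cp^{2/3}$.*

We call the vertices of $\Delta(G)$ its **points**.

**Theorem 1.2.** *Suppose that $1\le N\le p^{1/3}$.*

1. *For every $K\ge1$, with probability at least $1-C/K$, the number of points lies between $Np^{2/3}/K$ and $KNp^{2/3}$.*
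2. *For each color, the expected number of tetrahedra not containing the point of that color with the most tetrahedra is at most $CNp^{2/3}$.*
3. *For every $j$ there is $c_j>0$ such that $\mathbb P_p(r\ge j)\ge c_j$ for all large $p$.*

For $N=1$, these theorems give $h=p/3-p^{2/3+o(1)}$ in probability. They then hold without the connectedness assumption as well (Proposition 4.3).

Our model can be compared with several others. Dunfield and Thurston [DT, §2] proposed the uniform triangulation of a closed 3-manifold as the most natural random 3-manifold. They asked whether it is hyperbolic or irreducible, and how many vertices it has. The difficulty is that a random gluing is almost never a manifold, which Petri and Raimbault [PR] avoid by truncating the tetrahedra. Theorems 1.1 and 1.2 answer these questions for colored triangulations. No hyperbolic summand appears, nor any lens space other than $\mathbb{RP}^3$.

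The closest work is that of Chapuy and Perarnau [CP]. They proved that $|\mathcal M_p|=p^{p/3}\exp(O(p))$, with a lower bound obtained by attaching handles, and deduced that the uniform model has $O(p/\ln p)$ points. They expected the true order to be $O(\ln p)$. Theorem 1.2 shows that it is $p^{2/3}$.

Graphs of fixed degree were classified by Gurau and Schaeffer [GS]. Connected sums of handles appear in the work of Fusy, Lionni and Tanasa [FLT] on graphs in which a related parameter is fixed. In our model the degree can be proportional to $p$.

An estimate up to exponential factors cannot rule out a small summand, so we compare partition functions up to constant factors instead. In Section 2 we decompose a manifold graph into pieces, using the switchings of Lins [Lin], and we assign to each piece an integer defect. In Section 3 we find the order of $Z_{p+1}/Z_p$. We use the switching method for random graphs [Wor] and a version of Kesten's pattern argument [Kes]. In Section 4 we show that each unit of defect costs a factor of about $p^{-1/3}$, or less. A piece has about $p$ possible locations, so only defects up to 3 survive.

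Throughout, $C,c>0$ are absolute constants that may change from line to line. In particular they do not depend on $N$, which is held fixed when we compare different sizes.

### Colored graphs, bubbles and Gurau degree

A **graph of order $p$** has $p$ black and $p$ white vertices. Its edges of color $k\in\{0,1,2,3\}$ are given by a bijection $\alpha_k$ from black to white vertices. A **$kl$-face** is a cycle whose colors alternate between $k$ and $l$. An **$\hat i$-bubble** is a component of the subgraph without color $i$, and we identify it with its set of black vertices. Let $v_i$ be the number of $\hat i$-bubbles, and let $v=\sum_iv_i$.

The bubbles correspond to the points of $\Delta(G)$. For a bubble with $n$ black vertices and $f$ faces, the link of the point is a surface of Euler characteristic $f-n$. We call $G$ a **manifold graph** if all these surfaces are spheres, that is, if $\Delta(G)$ is a possibly disconnected manifold. Such a graph has $2p+v$ faces. If it is connected, its degree is therefore
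$$\omega=p+3-v. \tag{1}$$
The graph of order 1 is the **melon**. It represents $S^3$.

A **root** is a distinguished black vertex. A rooted connected graph has no nontrivial automorphism, so its vertices have a canonical numbering. All arbitrary choices below are made by fixed rules. An operation on rooted graphs **can be undone in $B$ ways** if each result comes from at most $B$ pairs consisting of a graph and a choice of the operation.

### Switchings

To **switch** two edges of color $k$ is to exchange their white ends. For each $l\ne k$, this splits their $kl$-face if they share it, and merges their two $kl$-faces otherwise. The two edges form a **$\rho_n$-pair** if they share exactly $n$ faces.

**Lemma 1.3** ([Lin], [BG, §4]). *Let $G$ be a manifold graph. Each of the following switches gives a manifold graph.*

1. *Switching a $\rho_2$-pair of color $k$ that lies on two different $kl$-faces. This splits its $\hat l$-bubble into two bubbles, each containing one of the new edges. The other bubbles and the manifold are unchanged.*
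2. *Switching a $\rho_3$-pair. This splits each of its three bubbles in the same way.*
3. *Switching two edges of the same color that lie in no common bubble. This is the inverse of 2. It forms the connected sum of two components, or adds a summand $S^1\times S^2$ to one component.*

The statements about bubbles follow from Euler's formula, and the topological ones are proved in the references.

## 2. Structure of manifold graphs

### 2.1 Rings and pieces

Let $H=(\alpha_k)$ be a manifold graph, let $\sigma=(\sigma_0,\dots,\sigma_3)$ be permutations of its black vertices, and put $H\sigma=(\alpha_k\sigma_k)$. We call the components of $H$ **pieces** and the cycles of $\sigma_k$ **$k$-rings**. A fixed point is a *trivial* ring.

For a set $I$ of at least two colors, define a bipartite multigraph $F_I$. Its vertices are the components of the $I$-colored subgraph of $H$ and the rings with color in $I$. For each black vertex $b$ and each $k\in I$, an edge $(b,k)$ joins the component and the $k$-ring that contain $b$. We write $F$ when $I$ contains all four colors, and $\beta$ for the cycle rank of $F$.

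**Definition 2.1.** The pair $(H,\sigma)$ is a **presentation** of $H\sigma$ if the four graphs $F_{\hat i}$ are forests.

When all pieces are melons, $F$ is a constellation, similar to those used in [FLT].

**Proposition 2.2.**

1. *If $(H,\sigma)$ is a presentation, then $G=H\sigma$ is a manifold graph, and its $I$-colored components correspond to the components of $F_I$. If $G$ is connected, it represents the connected sum of the pieces and of $\beta$ copies of $S^1\times S^2$, and*
$$\omega(G)=3\beta+\sum_{P\text{ piece}}\omega(P). \tag{2}$$
2. *Every manifold graph has a unique presentation in which $H$ has no $\rho_3$-pair.*

*Proof.* Write each ring $(b_1\cdots b_d)$ as $(b_1b_2)\cdots(b_{d-1}b_d)$, and apply these transpositions one at a time. By the forest condition, each is a switch as in Lemma 1.3(3), and lowers $v$ by 3. There are $\beta-1+\#\{\text{pieces}\}$ of them when $G$ is connected. This gives the first statement.

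For existence, switch $\rho_3$-pairs until none remains. Read backwards, the switches with color different from $i$ form a forest on the $\hat i$-bubbles of the final graph. The transpositions of one color thus form a forest on the black vertices, and the cycles of their product are the components of this forest. So we obtain a presentation.

For uniqueness, we show that distinct $b,b'$ lie in the same $k$-ring exactly when their $k$-edges form a $\rho_3$-pair of $G$. One direction follows from the first statement. Conversely, suppose that two distinct $k$-rings are joined by a path in $F_{kl}$ for each $l\ne k$. Any two of these three paths give trails with the same ends in a common forest $F_{\hat i}$. So all three use the same edges, which must have color $k$. Their first two edges $(x,k),(y,k)$ then meet at a $kl$-face of $H$ for every $l$. This gives a $\rho_3$-pair in $H$, a contradiction.

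Finally, if a $k$-ring is replaced by fixed points, its elements lie on distinct $kl$-faces. Hence the cyclic order of the ring is the order in which the $kl$-face of $G$ visits it. This determines $\sigma$, and then $H$. ∎

From now on, the pieces and rings of $G$ are those of this canonical presentation. A **node** is a black vertex whose piece is a melon. A **ring graph** is a connected manifold graph all of whose pieces are melons. A **$kl$-cluster** is a class of nodes under the equivalence relation generated by sharing a $k$-ring or an $l$-ring. A set of nodes is **linked** if the relation of sharing a cluster makes it connected.

We will use two consequences of the definition. Splitting rings, or replacing $H$ by a manifold graph whose bubbles refine those of $H$, preserves the forest condition. Also, if $H$ itself has a presentation $(H',\sigma')$, then $(H',\sigma'\sigma)$ is a presentation of $H\sigma$, and its rings contain those of $\sigma$ and $\sigma'$.

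**Tubes.** Let $k_1,\dots,k_m$ be distinct colors, with $m\in\{3,4\}$. To add a **tube** from $a$ to $z$, create nodes $u_1,\dots,u_{m-1}$. Insert $u_1$ just after $a$ in its $k_1$-ring, let $\{u_{t-1},u_t\}$ be a $k_t$-ring for $1<t<m$, and insert $u_{m-1}$ just after $z$ in its $k_m$-ring. The other rings of the new nodes are trivial. If $u_{m-1}$ is inserted just *before* $z$ instead, we say that the tube has a **free end**.

- A **neutral tube** has colors $(0,1,2,3)$. It can always be added, and it merges no bubbles.
- An **$i$-tube** uses the three colors other than $i$. It can be added when $a$ and $z$ lie in different $\hat i$-bubbles. It merges these two bubbles and no others.

A tube creates no new bubble. Adding one to a connected graph raises $\omega$ by 3.

### 2.2 Rigid graphs

Following Lins, a connected manifold graph is **rigid** if it has no $\rho_2$-pair and no $\rho_3$-pair. We exclude the melon. The 4-dimensional cube, colored by directions, represents $S^3$. Its antipodal quotient $Q_0$ has order 4 and represents $\mathbb{RP}^3$. Both are rigid and have degree 3.

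**Proposition 2.3.** *A rigid graph of order $n$ satisfies $3\le\omega<n\le C\omega$. If $\omega=3$, it is the cube or $Q_0$. There is $\theta\in[\frac1{10},\frac13)$ such that at most $C^\omega\omega^{\theta\omega}$ rooted rigid graphs have degree $\omega$.*

The strict inequality $\theta<1/3$ is what we need. With $\theta=1/3$, the count is essentially the argument of [CP].

*Proof.* We first show:

$(*)$ For distinct colors $i,j,k$, no $k$-edge has both ends on one $ij$-face.

Suppose that $bw$ is such an edge. The $i$-edges at $b$ and $w$ share their $ij$-face and their $ik$-face, so they coincide. The same holds for the $j$-edges. The edges of the fourth color at $b$ and $w$ then share three faces, so they coincide too, and the graph is the melon. This proves $(*)$.

In particular all faces have length at least 4. By Euler's formula, every bubble has at least 4 black vertices, with equality exactly when all its faces have length 4. Writing $n_i(b)$ for the size of the $\hat i$-bubble of $b$, we have
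$$\omega-3=n-v=\sum_b\Big(1-\sum_i\frac1{n_i(b)}\Big).$$
Each term is nonnegative, and it is at least $1/20$ if $b$ lies on a face longer than 4.

Suppose that all faces within distance 5 of some vertex have length 4. A path of length 5 from this vertex repeats a color, and can be shortened by commuting colors. So all vertices are within distance 4, all faces have length 4, and the graph is a quotient of the cube. Since its bubbles have 8 vertices, it is the cube or $Q_0$. In every other case, each vertex is within distance 6 of a black vertex on a longer face, so $\omega-3\ge cn$. Also $\omega<n$, since $v\geq4$.

We turn to the count. Let $\kappa_{kl}$ be the number of $kl$-faces. We may fix $n$, the $\kappa_{kl}$ and the $v_i$. Put $g_{01}=\kappa_{01}-v_2-v_3$, and similarly for the other pairs of colors. Euler's formula for the four kinds of bubbles gives $g_{01}=g_{23}$ and $g_{01}+g_{02}+g_{03}=n-v$. After permuting the colors, we may assume $g_{01}\le(n-v)/3$.

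The graph is obtained from an ordered list of its $\hat3$-bubbles and an ordered list of its $\hat2$-bubbles, each with a root, by gluing the two copies $x^+,x^-$ of every $01$-face $x$. The lists are planar, so there are at most $C^n$ of them [Tut]. Each face can be glued in at most $n$ ways. Each rooted graph is obtained at least $v_2!\,v_3!\ge C^{-n}n^{v_2+v_3}$ times. Hence the number of graphs is at most
$$C^n\,n^{\kappa_{01}-v_2-v_3}=C^nn^{g_{01}}. \tag{3}$$
This suffices if $g_{01}\le(n-v)/3-n/60$. Otherwise
$$\kappa_{01}+\kappa_{23}=2g_{01}+v\ge19n/30,$$
and we will improve (3).

Call a face *short* if its length is at most 60, and *long* otherwise. There are at most $n/30$ long faces for each pair of colors. So at most $2n-4(\kappa_{01}-n/30)$ vertices lie on long $01$-faces. Call a short $23$-face *good* if at most three of its vertices lie on long $01$-faces. The number of good faces is at least
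$$\kappa_{23}-\frac n{30}-\Big(\frac n2-\kappa_{01}+\frac n{30}\Big)\ge\frac n{15}.$$
We can thus select $\eta n$ good faces that meet pairwise disjoint sets of short $01$-faces, for an absolute $\eta>0$.

Given a good face $f$, form a connected auxiliary graph on the copies $x^\pm$ of the short $01$-faces that it meets. It has an edge $x^+x^-$ for each such $x$. It also has an edge for each arc of $f$ between consecutive vertices on short $01$-faces. An arc is attached to $x^+$ if it ends with color 2, and to $x^-$ if it ends with color 3.

Some edge $x^+x^-$ is not a bridge. Otherwise, contracting the arcs would give a tree with at least two leaves, and each leaf would be a single copy carrying a loop. A loop is an arc of odd length, and this length is not 1 by $(*)$. Each loop therefore has at least two inner vertices, all on long $01$-faces. This contradicts the goodness of $f$.

So each selected face provides a short face $x$ and a path of bounded length from $x^+$ to $x^-$. This path uses only the gluings of other $01$-faces met by $f$, none of which is provided by another selected face. Once all the remaining faces are glued, there are only $O(1)$ possible gluings for each of these $\eta n$ faces $x$. This saves a factor $C^{-n}n^{\eta n}$ in (3). Since $\omega<n\le C\omega$, the proposition follows. ∎

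### 2.3 Defects

Let $P$ be a piece of $G$. Switch $\rho_2$-pairs of $P$ until none remains. Say that this takes $m$ steps and gives $P_1$. A switch inside a piece is also a switch of the whole graph, at the same white vertices. If it is a $\rho_2$-switch in the piece, it raises $v$, and hence the number of faces, by one. So it is a $\rho_2$-switch in the whole graph too. Applied to $P_1$, this shows that the pieces of $P_1$ are melons or rigid graphs $Q_1,Q_2,\dots$

The **defect** of $P$ is
$$\delta(P)=m+\sum_a\omega(Q_a).$$
It vanishes only for the melon. By Lemma 1.3 and (2), $P$ represents the connected sum of the $Q_a$ and of $(\omega(P)-\delta(P))/3$ copies of $S^1\times S^2$.

**Definition 2.4.** A **modification** of $G\in\mathcal M_p$ with **gain** $\delta\ge0$ is a pair $(G',S)$ with the following properties.

- $G'$ is a connected manifold graph with the same root, whose black vertices are those of $G$ and possibly some new ones.
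- $\omega(G')=\omega(G)-\delta$.
- $S$ is a set of black vertices containing all the new ones and at least one old one.
- Every bubble of $G'$ disjoint from $S$ is a bubble of $G$.

**Proposition 2.5.** *Let $\mathcal P$ be a nonempty set of pieces of $G$, none a melon, with total defect $\delta$. There is a modification $(G',S)$ with gain $\delta$ and $|S|\le C\delta$, whose non-melon pieces are those of $G$ outside $\mathcal P$. Each $(G',S)$ arises from at most $C^\delta\delta^{\theta\delta}$ pairs $(G,\mathcal P)$ of total defect $\delta$. If $\mathcal P$ is a single piece, then $S$ is linked.*

To prove this, we need to count sequences of $\rho_2$-switches.

**Lemma 2.6.** *Fix a manifold graph $G_1$ and a set $W$ of its white vertices. At most $C^{m+|W|}m^{m/10}$ manifold graphs can be turned into $G_1$ by $m$ successive $\rho_2$-switches whose white ends lie in $W$.*

*Proof.* Read the sequence backwards from $G_1$. Each *step* switches two $k$-edges that lie on a common $kl$-face and in different $\hat l$-bubbles. We call $\{k,l\}$ its *type*. Bubbles only merge during this process.

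For each step, put a mark on the two edges of $G_1$ of its color that end at its two white vertices. Marks of later steps are placed closer to the white vertex. Executing a step means cutting at its two marks and reconnecting crosswise. The steps can now be executed in any order, with the same final result. There are at most $C^{m+|W|}$ ways to place $2m$ unpaired marks, so it remains to encode their pairing.

Fix an order of execution and colors $k,l$. The *history* of the $kl$-faces is the graph whose vertices are the initial faces, the final faces, and the steps of color $k$ or $l$. Each face that exists at some time gives an edge, from its creation to its end. Steps have degree 3.

In the original order, the history is a forest. Indeed, faces already connected in the history lie in the same $\hat i$-bubble for both $i\notin\{k,l\}$, while a step merges two $kl$-faces only if they lie in different $\hat i$-bubbles for one such $i$. The numbers of vertices, edges and components of the history do not depend on the order. So it is a forest in every order.

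Put $x=480$. Call two marks of unexecuted steps *close* if they lie on a common face, and one of the two arcs between them carries fewer than $x$ such marks. A decoder asks, for each close pair not yet examined, whether it is a step, and executes it if so. When there is nothing to ask, it receives as a *hint* the earliest unexecuted step of the original order, and executes it. Each execution creates $O(1)$ new close pairs. So there are $O(m)$ questions in total.

Consider a hinted step, of type $\{k,l\}$. All earlier steps have been executed, so its two marks lie on faces already connected in the $kl$-history. As the history is a forest, the step splits a face. Its marks are not close, so each of the two resulting faces carries at least $x$ marks.

Give each step weight 2, and give each initial face its number of marks as weight. The total weight of the history is at most $4m$. All three branches at the hinted step have weight at least $x$. The incoming branch contains the initial faces of the marks just mentioned, and the outgoing branches contain the steps that use them. A forest with $t$ such vertices has at least $t$ disjoint branches of weight at least $x$, so $t\le4m/x$.

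Over the six types there are at most $24m/x=m/20$ hints, each with at most $4m^2$ values. Together with the answers, they determine the pairing. ∎

*Proof of Proposition 2.5.* Perform the $\rho_2$-switches in the pieces of $\mathcal P$, and call the result $G_1$. Next, replace each resulting rigid piece $Q_a$ by melons on the same black vertices, keeping all the rings. Root $Q_a$, and join these melons in a chain by neutral tubes, in the canonical order of the vertices of $Q_a$. Call the result $G'$. The second stage does not change $\beta$, so (2) gives $\omega(G')=\omega(G)-\delta$.

Let $S$ consist of the black vertices of the $Q_a$, the new nodes, and the nodes of $G_1$ whose melon contains a switched white vertex. Bubbles disjoint from $S$ were never changed, and $|S|\le C\delta$ by Proposition 2.3.

To undo the construction, specify which elements of $S$ are new. Their tubes give the chains. Then choose a rooted rigid graph for each chain, which recovers $G_1$, and apply Lemma 2.6. By Proposition 2.3, there are at most $C^\delta\delta^{\theta\delta}$ possibilities. The pieces of $\mathcal P$ are those that meet $S$.

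Now suppose that $\mathcal P=\{P\}$. All black vertices of $P$ are nodes of $G'$, and each ring of $P_1$ lies in a ring of $G'$. Let $\mathcal K$ be the set of clusters of $G'$ that meet $S$, so that $|\mathcal K|\le6|S|$.

Let $A$ be a nontrivial $k$-ring of $P_1$. It gives a $\rho_3$-pair of $P_1$. Since $P$ has no such pair, one of its three faces, say with colors $k,l$, contains a switched white vertex. In the graph $F_{kl}$ of $P_1$, follow the path from $A$ towards this vertex, up to the first piece that meets $S$. The pieces crossed before it are melons. So $A$ lies in a cluster of $\mathcal K$.

Since $P_1$ is connected and the tubes join the vertices of each $Q_a$, the intersection graph of $\mathcal K$ is connected. For each edge of a spanning tree of this graph, add to $S$ a node common to the two clusters. The enlarged set is linked and has size at most $C\delta$. Recovering the original set from it costs a factor $C^\delta$. ∎

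## 3. Growth of the partition function

The **ring model** is the restriction of the manifold model to ring graphs. We write $Z^\circ_p$ for its partition function, and put
$$\Lambda=\max(N,p^{1/3}),\qquad\lambda=\Lambda/N.$$
In particular $pN^{-3}\le\lambda^3$, with equality when $N\le p^{1/3}$.

**Theorem 3.1.** *For all $p\geq1$ and $N\ge1$,*
$$c\lambda Z_p\le Z_{p+1}\le C\lambda Z_p,$$
*and the same holds for $Z^\circ_p$.*

For bounded $p$ both partition functions lie between 1 and a constant, so we may assume that $p$ is large. We prove the lower bounds first, then the upper bound for the ring model, and finally transfer it to the manifold model.

### 3.1 Lower bound

The argument is the same in both models. A **leaf** is a node, other than the root, whose $0$-ring is its only nontrivial ring. Let $\mu$ be the number of leaves. Inserting a leaf after a black vertex preserves $\omega$, so
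$$Z_{p+1}\,\mathbb E_{p+1}[\mu]=pZ_p. \tag{4}$$
In particular $Z_{p+1}\ge Z_p$.

A neutral tube can be added in $p^2$ ways, and this can be undone in $p+3$ ways. Together with monotonicity, this gives $Z_{p+3}\ge c\lambda^3Z_p$. Deleting three leaves gives
$$Z_{p+3}\,\mathbb E_{p+3}[\mu(\mu-1)(\mu-2)]\le(p+2)^3Z_p.$$
Hence $\mathbb E_p[\mu]\le Cp/\lambda$, and (4) gives the lower bound.

### 3.2 Upper bound for the ring model

We will prove
$$Z^\circ_p\le CZ^\circ_{p-1}+CpN^{-3}Z^\circ_{p-3}. \tag{5}$$
By the lower bound, the right side is at most $C\lambda Z^\circ_{p-1}$, as required.

Write each ring as $(b_1\cdots b_d)$, and call the pairs $b_tb_{t+1}$, for $t<d$, its **links**. They form a connected multigraph $\Gamma$ on the nodes, of maximum degree at most 8. The links with color different from $i$ form a forest whose components are the $\hat i$-bubbles. By (1) and (2),
$$p=v+3\beta-3. \tag{6}$$

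**Graphs with $v\ge p/40$.** At least $p/80$ bubbles have at most 320 nodes. Take such an $\hat i$-bubble not containing the root. By connectedness it contains a node $x$ such that $y=\sigma_i(x)$ lies outside it. Delete $x$, and for each $k\ne i$ insert the rest of its $k$-ring, as a block, after $y$.

In $F_{\hat i}$ this glues two different trees along the stars of $x$ and $y$. In the other forests it folds one star onto the other. We obtain a ring graph of order $p-1$ and the same degree. There are at least $cp$ choices, and the operation can be undone in $Cp$ ways. So these graphs have total weight at most $CZ^\circ_{p-1}$.

**Graphs with $v<p/40$.** Let $Z'$ be their total weight. The numbers $t_k$ of $k$-links satisfy $\sum_{k\ne i}t_k=p-v_i$. Thus $t_k\le p/3+2v/3\le0.35\,p$.

*Step 1: large rings are rare.* Let $w_d$ be the total weight of these graphs with a distinguished $k$-ring of size $d$. Take a node $x$ out of a ring of size $d+1$, and insert it after a node $z$ outside that ring. For a given $z$, at most three choices of $x$ violate a forest condition, and at most one disconnects the graph. The other choices preserve $v$ and $\omega$.

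To undo the move, choose one of $d$ positions in the ring, and a node in another nontrivial $k$-ring. There are at most $2(t_k-d+1)\le0.7(p-d-1)$ such nodes when $d\geq3$. Hence $(d-3)w_{d+1}\le0.7\,d\,w_d$, and so $w_{d+1}\le0.8\,w_d$ for $d\ge24$. Therefore, for every $\varepsilon>0$ there is $M$ such that graphs of total weight at least $Z'/2$ have at most $\varepsilon p$ nodes in rings larger than $M$.

*Step 2: the colors are mixed.* Fix $k$, and let $A_m$ be the set of nodes at distance at least $m$ in $\Gamma$ from the ends of all $k$-links. For $m\ge1$, the links touching $A_m$ form a forest on $A_{m-1}$. For each $i\ne k$, at least $|A_m|-v_i$ of them have a color different from $i$. Summing over $i$ gives $3|A_m|-v\le2|A_{m-1}|$. Hence $|A_{10}|\le(2/3)^{10}p+v<p/20$. So at least $4p/5$ nodes are within distance 10 of links of all four colors. We call them *central*.

Cut a spanning tree of $\Gamma$ into connected parts of size between $M_0$ and $9M_0$, where $M_0$ is a large constant. At least $cp$ parts have half of their nodes central. Each of these contains four central nodes at mutual distance greater than 22. Its 11-neighborhood is then a connected set $A$ of bounded size that contains at least four links of each color.

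Each node lies in boundedly many of these sets. By Step 1, graphs of total weight at least $Z'/2$ have at least $cp$ such sets $A$ that avoid the root and meet only rings of bounded size.

*Step 3: rebuilding.* Let $F_A$ be the connected subgraph of $F$ formed by the nodes of $A$, their rings, and the edges between them. Delete the nodes of $A$. We call the nonempty remainders of their rings *ports*.

A nonempty set of ports can be *joined* as follows. Create a node $u$, and treat the ports in turn. For a port of color $k$:

- for each $i\ne k$ such that the port lies in the $\hat i$-bubble of $u$, insert a new node after $u$ in its $i$-ring, and call this node $u$;
- then insert the port, as a block, after $u$ in its $k$-ring.

The first operation gives $u$ a fresh $\hat i$-bubble, so the second respects the forest conditions. At the end, for each $i$, the new nodes and the treated ports with color different from $i$ lie in a single $\hat i$-bubble. The new nodes and their rings form a tree in $F$.

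Suppose that $A$ meets more than four bubbles, or that $F_A$ has a cycle. Join all the ports. The bubbles that met $A$ are replaced by four bubbles, and $\beta$ drops by the cycle rank of $F_A$. By (6), we get a ring graph of order between $p-C$ and $p-1$, whose degree has not increased. This can be undone in $Cp$ ways.

Otherwise $F_A$ is a tree, and $A$ lies in a single $\hat i$-bubble for each $i$. Removing the $i$-rings cuts $F_A$ into $a\ge5$ components. Partition the ports with color different from $i$ according to their $\hat i$-bubbles after the deletion of $A$. If there are $a'$ classes, then there are $a+a'-1$ such ports, because the $a+a'$ subtrees are glued along them into one tree. So the number of these ports exceeds the number of classes by at least 4.

We can therefore choose greedily, for each $i$, two ports in the same class, in such a way that the four pairs form a forest. Divide the ports into two sets that separate all four pairs, and join each set. The result is connected, $v$ is unchanged, and $\beta$ has dropped by one. So it has order $p-3$ and degree $\omega-3$. This can be undone in $Cp^2$ ways.

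Double counting gives $cpZ'\le CpZ^\circ_{p-1}+Cp^2N^{-3}Z^\circ_{p-3}$. This proves (5). ∎

### 3.3 The weight of a modification

An **extension** of a modification $(G',S)$ of $G$ is a pair $(G^*,S)$, where $G^*$ is obtained by adding tubes to $G'$. These tubes start in $S$, with at most four at each vertex, and they have free ends at vertices of $G$.

**Lemma 3.2.** *Consider one of the two models, write $\tilde Z_p$ and $\tilde{\mathbb E}_p$ for its partition function and expectation, and assume that it satisfies the upper bound of Theorem 3.1. Let $\mathcal A$ be a finite set. Suppose that each element of $\mathcal A$ determines a graph $G\in\mathcal M_p$ and a modification $(G',S)$ with gain $\delta$, where $G'$ belongs to the model and $|S|\le s=O(p)$. Suppose also that:*

- *each $(G',S)$ comes from at most $B$ elements;*
- *each $G^*$ occurs in extensions of these modifications with at most $L(G^*)$ sets $S$.*

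*Then*
$$\sum_{\mathcal A}N^{-\omega(G)}\le B\,C^s\,\Lambda^{-\delta}\,\tilde Z_p\max_{p\le p^*\le p+9s}\tilde{\mathbb E}_{p^*}[L].$$

*Proof.* We may fix the number $j\le s$ of new vertices. If $N\ge p^{1/3}$, take $G^*=G'$. The claim follows from $\tilde Z_{p+j}\le C^j\tilde Z_p$.

Let $N<p^{1/3}$, and put $q=j+\delta$. By (1), $v(G')=v(G)+q$. At most $v(G)-4$ bubbles of $G'$ avoid $S$, so $S$ meets at least $q+4$ bubbles. In particular $q\le4s$. For each color $i$, choose a representative in $S$ of each $\hat i$-bubble that meets $S$.

We perform $q$ steps. At each step, take the first color $i$ with two unused representatives, and choose any black vertex $z$ of $G$. One of the first two unused representatives is not in the $\hat i$-bubble of $z$. Add an $i$-tube from it, with a free end at $z$, and declare it used. The unused representatives remain in distinct bubbles, so all $q$ steps can be carried out.

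Each of the $p^q$ sequences of choices gives an extension of order $p^*=p+j+2q$ and degree $\omega(G)-\delta+3q$. In $G^*$, the first node of each added tube lies at most four places after its starting vertex in a ring. So, given $(G^*,S)$, there are at most $C^s$ possibilities for the tubes, and they determine $G'$. One bit per step, telling which representative was used, then recovers the sequence of vertices $z$. Therefore
$$p^qN^{\delta-3q}\sum_{\mathcal A}N^{-\omega(G)}\le BC^s\,\tilde Z_{p^*}\,\tilde{\mathbb E}_{p^*}[L].$$
Now $p^qN^{-3q}=\lambda^{3q}$ and $\tilde Z_{p^*}\le(C\lambda)^{j+2q}\tilde Z_p$. The remaining factor is $N^{-\delta}\lambda^{j-q}=\Lambda^{-\delta}$. ∎

### 3.4 Upper bound for the manifold model

Apply Proposition 2.5 to all the non-melon pieces of $G$. Their total defect satisfies $\delta\le\omega<p$. Then apply Lemma 3.2 in the ring model, with $L$ the number of all vertex sets of size at most $C\delta$. We get
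$$Z_p\le Z^\circ_p\Big(1+\sum_{1\le\delta<p}\big[C(p/\delta)^Cp^{\theta-1/3}\big]^\delta\Big)\le Z^\circ_p\exp(Cp^{1-c}),$$
since the bracket is below 1 for $\delta\ge Cp^{1-c}$. As $Z^\circ_p\le Z_p$, it follows that
$$Z_{p+j}\le\exp(o(p))\,(C\lambda)^jZ_p\qquad(j\le p), \tag{7}$$
uniformly in $N$. Kesten's pattern argument removes the factor $\exp(o(p))$. Put $j=\lfloor\varepsilon p\rfloor$, where $\varepsilon$ is a small constant.

Suppose that $N\ge p^{1/3}$. To a graph with at most $j$ leaves, add $j$ leaves in order, each after an old vertex. There are $p^j$ choices, and this can be undone in $(2j)^j$ ways. By (7),
$$\mathbb P_p(\mu\le j)\le\exp(o(p))\,(C\varepsilon)^j\to0.$$
Hence $\mathbb E_p[\mu]\ge cp$, and (4) gives $Z_p\le CZ_{p-1}$.

Suppose that $N<p^{1/3}$. Let $\tau$ be the number of triples of non-root nodes that form a neutral tube. Adding a neutral tube raises $\tau$ by at most 3. To a graph with $\tau\le j$, add $j$ neutral tubes between old vertices. There are $p^{2j}$ choices, and this can be undone in $(4j)^j$ ways. By (7),
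$$\mathbb P_p(\tau\le j)\le\exp(o(p))\Big(\frac{Cj\lambda^3N^3}{p^2}\Big)^j\le\exp(o(p))\,(C\varepsilon)^j\to0.$$
Hence $\mathbb E_p[\tau]\ge cp$.

If deleting one of these tubes leaves the graph connected, we delete it. This lowers $\omega$ by 3 and can be undone in $p^2$ ways. Otherwise we replace it by a $2$-tube. This lowers the order by one, preserves $\omega$, and can be undone in $p$ ways. Thus
$$cpZ_p\le pZ_{p-1}+p^2N^{-3}Z_{p-3}\le Cp\lambda Z_{p-1}.$$
This completes the proof of Theorem 3.1. ∎

## 4. Manifold model

Theorem 1.1 will follow from the next estimate.

**Proposition 4.1.** *For $\delta\geq1$, the expected number of pieces of defect $\delta$ is at most*
$$p\,\big[(C\ln p)^C\,\delta^{\theta}\,\Lambda^{-1}\big]^{\delta}.$$

Its proof requires a bound on the number of linked sets, and so on the sizes of clusters.

### 4.1 Clusters

**Lemma 4.2.** *Fix colors $k,l$, and let $X_n$ be the total size of the $n$ largest $kl$-clusters. Then $\mathbb E_p\binom{X_n}{K}\le C^Kp^{2n}$ for all $K\geq0$ and $n\ge1$.*

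*Proof.* We count sets $U$ of $K$ nodes that meet at most $n$ $kl$-clusters, and we may assume $1\le K\le p$. Let $i,j$ be the other two colors.

View a cluster as a plane tree, whose vertices are its $k$-rings and $l$-rings and whose edges are its nodes. In each cluster that meets $U$, take the smallest subtree $T$ containing the edges in $U$. Call a vertex of $T$ *special* if its degree in $T$ is not 2, or if it touches an edge of $U$. The special vertices cut these subtrees into at most $4K$ paths in total, and each element of $U$ is one of the paths.

Split each special ring into arcs, one starting at each of its edges in $T$. This separates the paths of $T$ from one another in $F_{\hat i}$. Root $T$ at a leaf, orient its paths away from the root, and list them in depth-first order. Join the last node of each path to the first node of the next one by an $i$-tube with colors $(k,j,l)$. We call the result the *chain* of $T$.

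In $F_{\hat i}$, each subtree $T$ has been replaced by another tree, and the tubes create no cycle in the other forests. The graph remains connected and $\beta$ is unchanged. Let $S$ consist of the end nodes of the paths and the new nodes. We obtain a modification with gain 0 and $|S|\le CK$.

Given $(G',S)$, there are at most $C^K$ possibilities for $(G,U)$. Indeed, specify which elements of $S$ are new. The paths now lie in distinct $kl$-clusters, so the tubes give their order in each chain. It remains to specify the shapes of the plane trees, the directions of the paths and the colors at their ends, and the paths that form $U$. These data tell how to reassemble the rings.

Consider an extension $(G^*,S)$. The path in $F_{\hat i}$ from the first to the last node of a chain passes through all the tubes of the chain. Its only rings of color $j$ are the middle rings of these tubes, so its two ends determine the tubes. Each remaining element of $S$ is an end of a chain, or lies a bounded number of places before a tube node in a ring. We can thus take $L=C^Kp^{2n}$. Lemma 3.2, with $\delta=0$, concludes the proof. ∎

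### 4.2 Topology of the complex

*Proof of Proposition 4.1.* We may assume $\delta<p$. Apply Proposition 2.5 to a single piece of defect $\delta$, and put $s=\lceil C\delta\rceil$. The set $S$ is linked, and it remains linked in every extension. In Lemma 3.2 we can therefore take for $L$ the number of linked sets of size at most $s$.

Let $X$ be the sum, over the six pairs of colors, of the total size of the $s$ largest clusters. To describe a linked set, choose one of its nodes. Then list the clusters of the elements found so far, one after another, and indicate the positions at which new elements first appear. The list has length at most $X$. Hence
$$L\le p^*\sum_{K<s}\binom XK\le p^*\Big(\frac{3(X+s)}s\Big)^s.$$
By Lemma 4.2, each of the six summands $X_s$ of $X$ satisfies $\mathbb E_{p^*}[(1+c)^{X_s}]\le2(p^*)^{2s}$. So $\mathbb E_{p^*}[X^s]\le(Cs\ln p)^s$, and $\mathbb E_{p^*}[L]\le p\,(C\ln p)^{s}$. Lemma 3.2, with $B=C^\delta\delta^{\theta\delta}$, gives the result. ∎

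*Proof of Theorem 1.1.* Let $r$ be the number of pieces isomorphic to $Q_0$, and let
$$h=\frac13\Big(\omega(G)-\sum_P\delta(P)\Big).$$
By (2) and Section 2.3, $h$ is a nonnegative integer.

We have $\Lambda\ge p^{1/3}$, $\delta<p$ and $\theta<1/3$. So the bracket in Proposition 4.1 is at most $p^{-c}$ for large $p$, and the terms with $\delta$ above a constant contribute $O(1/p)$, even when multiplied by $\delta$. The remaining terms give
$$\mathbb E_p\Big[\sum_P\delta(P)\Big]\le(\ln p)^Cp^{2/3},\qquad\mathbb P_p\big(\text{some piece has }\delta\ge4\big)\le(\ln p)^Cp^{-1/3}.$$

Suppose that all pieces have defect at most 3. Rigid graphs have degree at least 3. So a piece $P$ that produces a rigid graph needs no $\rho_2$-switch, and is itself rigid of degree 3. By Proposition 2.3, it represents $S^3$ or is $Q_0$. Every other piece represents a connected sum of $(\omega(P)-\delta(P))/3$ copies of $S^1\times S^2$. Proposition 2.2 now gives the homeomorphism.

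Finally, for a piece $Q_0$, we do not enlarge $S$ in Proposition 2.5, so it consists of four vertices and three tubes. In any extension, one element of $S$ determines it up to $O(1)$ choices. Taking $L=Cp$ in Lemma 3.2 gives $\mathbb E_p[r]\le Cp\Lambda^{-3}$. ∎

**Remark.** The bound (3) holds for all connected manifold graphs. Since $Z_p\ge1$, it gives $\mathbb P_p(\omega\ge\varepsilon p)\le C^p(p^{1/3}/N)^{\varepsilon p}$ for $N\geq p^{1/3}$. Thus the topology changes at $N\asymp p^{1/3}$. When $N\gg p^{1/3}$, we have $h=o(p)$ and $r=0$ with probability tending to one. When $N\ll p^{1/3}$, Theorem 1.2 gives $h\sim p/3$, and $\mathbb{RP}^3$ appears.

### 4.3 Geometry of the complex

*Proof of Theorem 1.2.* Here $p/\lambda=Np^{2/3}$. Let $Y_i$ be the number of black vertices outside the largest $\hat i$-bubble. At least $pY_i$ ordered pairs of black vertices lie in different $\hat i$-bubbles. Joining such a pair by an $i$-tube can be undone in $p+2$ ways. So
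$$pN^{-3}Z_p\,\mathbb E_p[Y_i]\le(p+2)Z_{p+2}.$$
Theorem 3.1 gives $\mathbb E_p[Y_i]\le CN^3\lambda^2=Cp/\lambda$, which proves statement 2. Since $v_i\le1+Y_i$, Markov's inequality gives the upper bound in statement 1.

Each leaf is alone in its $\hat0$-bubble, so $v\ge\mu$. Adding one leaf gives $pZ_p\,\mathbb P_p(\mu\le m)\le(m+1)Z_{p+1}$. Hence $\mathbb P_p(\mu\le m)\le C(m+1)\lambda/p$, which gives the lower bound.

For statement 3, put $p'=p-12j$. By Theorem 1.1, there is a constant $r_0$ with $\mathbb P_{p'}(r\le r_0)\ge1/2$. To such a graph, add $j$ copies of $Q_0$. Join the root of each copy to old vertices by four tubes with free ends, one $i$-tube for each $i$. There are $(p')^{4j}$ choices, and both the order and the degree increase by $12j$. The result has $j\le r\le r_0+j$, so the operation can be undone in a number $C_j$ of ways that depends only on $j$. Thus
$$\tfrac12\,(p')^{4j}N^{-12j}Z_{p'}\le C_j\,Z_p\,\mathbb P_p(r\ge j).$$
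Since $Z_p\le(C\lambda)^{12j}Z_{p'}$ and $\lambda^{12}=p^4N^{-12}$, statement 3 follows. ∎

### 4.4 Connectedness

**Proposition 4.3.** *Conditioned on being a manifold graph, $U^3_p$ is connected with probability $1-O(p^{-1/3})$.*

*Proof.* Take $N=1$. Let $a_p$ be the number of vertex-labelled manifold graphs of order $p$, divided by $p!^2$. The same quantity for connected graphs is $z_p=Z_p/p$. Considering the component of the first black vertex gives
$$a_p\le z_p+\sum_{k=1}^{p-1}z_ka_{p-k}.$$

Take rooted connected manifold graphs of orders $k\le p/2$ and $p-k$. Join the root of the first to four vertices of the second by one $i$-tube for each $i$, with free ends, and keep the root of the second. There are at least $(p/2)^4$ choices, and this can be undone in $Cp$ ways. By Theorem 3.1,
$$\sum_{k\le p/2}Z_kZ_{p-k}\le Cp^{-3}Z_{p+8}\le Cp^{-1/3}Z_p.$$
Hence $\sum_{k=1}^{p-1}z_kz_{p-k}\le Cp^{-1/3}z_p$. Induction gives $a_p\le Cz_p$, and then $a_p\le z_p(1+Cp^{-1/3})$. ∎

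## 5. Conclusion

We have determined the prime summands of a random colored 3-manifold for every weight $N^{-\omega}$ with $N\ge1$. Although every closed orientable 3-manifold is allowed, only $S^1\times S^2$ and $\mathbb{RP}^3$ appear. In particular, the fundamental group is with high probability a free product of copies of $\mathbb Z$ and $\mathbb Z/2$. For $N\ll p^{1/3}$, almost all tetrahedra share the same four points, so the degeneracy found in [Car] persists under the manifold condition.

Our results concern colored triangulations in dimension three. We do not treat the uncolored model of [DT], we do not construct a scaling limit, and we do not bound the number of triangulated spheres. An extension to higher dimensions would need a substitute for Proposition 2.3, whose proof relies on the planarity of the bubbles.

## References

[BG] P. Bandieri and C. Gagliardi, *Rigid gems in dimension n*, arXiv:1105.0507.

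[Car] A. Carrance, *Uniform random colored complexes*, arXiv:1705.11103.

[CP] G. Chapuy and G. Perarnau, *On the number of coloured triangulations of d-manifolds*, arXiv:1807.01022.

[DT] N. M. Dunfield and W. P. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006), 457–521.

[FLT] É. Fusy, L. Lionni and A. Tanasa, *Combinatorial study of graphs arising from the Sachdev–Ye–Kitaev model*, arXiv:1810.02146.

[GS] R. Gurau and G. Schaeffer, *Regular colored graphs of positive degree*, arXiv:1307.5279.

[Gur] R. Gurau, *Random Tensors*, Oxford University Press, 2016.

[Kes] H. Kesten, *On the number of self-avoiding walks*, J. Math. Phys. 4 (1963), 960–969.

[Lin] S. Lins, *Gems, Computers and Attractors for 3-Manifolds*, World Scientific, 1995.

[Pez] M. Pezzana, *Sulla struttura topologica delle varietà compatte*, Atti Sem. Mat. Fis. Univ. Modena 23 (1974), 269–277.

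[PR] B. Petri and J. Raimbault, *A model for random three-manifolds*, arXiv:2009.11923.

[Tut] W. T. Tutte, *A census of planar maps*, Canad. J. Math. 15 (1963), 249–271.

[Wor] N. C. Wormald, *Models of random regular graphs*, in Surveys in Combinatorics 1999, Cambridge University Press, 239–298.
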